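\documentclass[12pt,a4paper]{amsart}
\usepackage{amsopn,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\setcomp}[2]{\ensuremath{\left\{{#1}\;:\;\,{#2}\right\}}}
\newcommand{\tri}{{\displaystyle |\kern-.9pt|\kern-.9pt|}}
\newcommand{\st}{($*$)}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Quotients of smooth spaces]{Asplund spaces, fragmentability
and quotients of smooth spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space is Asplund if and only if it is isometric
to a quotient of a Banach space whose norm is Fr\'echet smooth, and that
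its dual ball is weak$^*$ fragmentable if and only if it is isometric to
a quotient of a Banach space whose norm is G\^ateaux smooth. Thus the
theorems of Ekeland and Lebourg and of Ribarska have exact converses once
quotients are allowed. Moreover, for every locally compact scattered
space $L$, the space $C_0(L)$ is isometric to a quotient of a Banach
space with a $C^\infty$-smooth norm.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, Banach spaces are real and topological spaces are Hausdorff.
Smoothness of a norm always means smoothness away from the origin. A
Banach space is {\em Asplund} if every continuous convex function on an
open convex subset of it is Fr\'echet differentiable on a dense $G_\delta$
subset of its domain \cite{asplund:68}. The following notion connects
differentiability in a Banach space to the topology of its dual ball.

\begin{defn}[cf.\ \cite{jr:85}]
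A metric $\rho$ {\em fragments} a topological space $K$ if, for each
$\eps>0$, every non-empty subset of $K$ has a non-empty relatively open
subset of $\rho$-diameter less than $\eps$. We call $K$ {\em fragmentable}
if some metric fragments it.
\end{defn}

For instance, $K$ is {\em scattered} precisely when it is fragmented by
the discrete metric. The basic necessary conditions for smoothness are as
follows.

\begin{thm}\label{known}
Let $X$ be a Banach space.
\begin{enumerate}
\item $X$ is Asplund if and only if the dual norm fragments
$(B_{X^*},w^*)$ \cite{np:75}.
\item If the norm of $X$ is Fr\'echet smooth then $X$ is Asplund
\cite{el:76}.
\item If the norm of $X$ is G\^ateaux smooth then $(B_{X^*},w^*)$ is
fragmentable \cite{ribarska:92}.
\end{enumerate}
\end{thm}

Part (3) builds on work of Preiss, Phelps and Namioka \cite{ppn:90}.
Neither (2) nor (3) can be reversed by renorming. Indeed, $C(K)$ is
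Asplund if and only if the compact space $K$ is scattered \cite{np:75},
and Haydon found a scattered $K$ for which $C(K)$ has no equivalent
G\^ateaux smooth norm \cite{haydon:90}.

Much subsequent work has looked for stronger topological conditions which
do produce smooth norms. If $K$ is Gruenhage compact \cite{smith:09}, or
is scattered compact and has the property {\st} of Orihuela, Smith and
Troyanski \cite{ost:12}, then $C(K)$ can be renormed to have a strictly
convex dual norm, and so to be G\^ateaux smooth. Smith's tree duplicate
$D$ shows in ZFC that the second result is not contained in the first
\cite{smith:11}. See \cite{smith:19} for general Asplund spaces and
\cite{smith:24} for a survey. These conditions are much stronger than
fragmentability: already $C[0,\omega_1]^*$ has no equivalent strictly
convex dual norm \cite{talagrand:86}.

Being Asplund, and having a fragmentable dual ball, are properties which
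pass to quotients. Haydon showed that having an equivalent Fr\'echet
smooth norm is not \cite{haydon:99}. We prove that quotients account for
the whole of the gap in Theorem \ref{known}.

\begin{thm}\label{main}
Let $X$ be a Banach space.
\begin{enumerate}
\item $X$ is Asplund if and only if it is isometric to a quotient of a
Banach space $Y$ whose norm is Fr\'echet smooth.
\item $(B_{X^*},w^*)$ is fragmentable if and only if $X$ is isometric to a
quotient of a Banach space $Y$ whose norm is G\^ateaux smooth.
\end{enumerate}
In both cases, $Y$ can be taken to be strictly convex as well, and to have
the same density character as $X$.
\end{thm}

There is no restriction on the density character, and no axioms beyond
ZFC are used. As a consequence, we can say exactly which compact spaces
occur in the duals of smooth spaces. A compact space is {\em
Radon--Nikod\'ym} if it is homeomorphic to a $w^*$-compact subset of the
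dual of an Asplund space.

\begin{cor}\label{compact}
A compact space is fragmentable (respectively, Radon--Nikod\'ym) if and
only if it is homeomorphic to a $w^*$-compact subset of the dual of a
Banach space having a G\^ateaux (respectively, Fr\'echet) smooth norm.
\end{cor}

By contrast, every $w^*$-compact subset of a dual space with a strictly
convex dual norm has {\st} \cite{ost:12}.

For spaces of continuous functions we can reach every order of smoothness.
It is shown in \cite[Section 3]{smith:11} that $C_0(D)$ has a
$C^\infty$-smooth bump function, following Haydon's result for trees
\cite{haydon:99}. The next theorem gives $C^\infty$-smooth norms, up to
quotients, for all scattered spaces, including Haydon's example from
\cite{haydon:90}.

\begin{thm}\label{cinfty}
If $L$ is locally compact and scattered then $C_0(L)$ is isometric to a
quotient of a Banach space whose norm, away from the origin, is
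$C^\infty$-smooth and depends locally on finitely many continuous linear
functionals.
\end{thm}

The closest earlier results known to us are Haydon's quotient example
mentioned above and, in the separable setting, Gasparis's theorem that a
space with a shrinking unconditional basis satisfying an upper
$p$-estimate, $p>1$, is a quotient of an isomorphically polyhedral space
\cite{gasparis:09}.

Here is the idea of the proof. We cover $X$ by a space $Y$ of transfinite
series. Each $y \in Y$ attains its norm on a small compact set, and
finitely many non-zero coefficients of $y$ determine this set up to
countably many choices. We add to the maximum over each such set a small
linear term which rewards the use of non-zero coefficients. The supremum of
the resulting functions is locally a finite maximum, and so it can be
smoothed. In the scattered case the small sets are points, and we are done.
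In general we repeat the construction inside each small set, infinitely
often.

Several ingredients are classical. The space $Y$ is a transfinite version
of the usual space with a monotone basis which maps onto a given separable
space (cf.\ \cite{schechtman:75}). The rewards are a modification of Day's
rearranged sums \cite{day:55}, and approximating a vector by means of its
largest coefficients goes back to Troyanski \cite{troyanski:71}. Taking the
last ordinal at which a maximum survives is the idea behind Talagrand
operators \cite{talagrand:86,haydon:96}. Smoothing by a locally finite
implicit equation is due to Kuiper (see \cite{bf:66}).

\section{The covering space}\label{cover}

Given a biorthogonal system $(e_\gamma,e_\gamma^*)_{\gamma\in\Gamma}$ in a
Banach space $Y$, we write
$\supp y=\setcomp{\gamma}{e^*_\gamma(y)\neq 0}$. The system is a {\em
strong Markushevich basis} if every $y\in Y$ lies in the closed linear span
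of $\setcomp{e_\gamma}{\gamma\in\supp y}$.

Fix a compact space $K$, a metric $\rho$ which fragments it, and a non-zero
closed subspace $X$ of $C(K)$. Let $\kappa$ be the density character of
$X$, and let $E$ be a dense subset of the unit sphere of $X$ having
cardinality at most $\kappa$. With $\nat=\{1,2,\dots\}$, list $E\times\nat$
as $(x_\gamma,n_\gamma)_{\gamma<\kappa}$, allowing repetitions. Give
$[0,\kappa]$ its order topology, set
\[
M=[0,\kappa]\times K\times\{1,-1\},
\]
and define $e_\gamma\in C(M)$ by
\[
e_\gamma(\alpha,t,\sigma)=
\begin{cases}
\sigma x_\gamma(t) & \text{if }\alpha>\gamma,\\
0 & \text{otherwise.}
\end{cases}
\]

\begin{defn}
The {\em covering space} $Y$ is the closed linear span of the $e_\gamma$,
$\gamma<\kappa$, in $C(M)$.
\end{defn}

For $y\in Y$ and $\alpha\leq\kappa$, put $y_\alpha=y(\alpha,\cdot,1)$. The
following statements hold for the $e_\gamma$, and hence on $Y$ by linearity
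and uniform approximation. Each $y_\alpha$ belongs to $X$, the map
$\alpha\mapsto y_\alpha$ is norm continuous, $y_0=0$, and
$y(\alpha,t,\sigma)=\sigma y_\alpha(t)$. Moreover,
\[
y_{\gamma+1}-y_\gamma=e_\gamma^*(y)x_\gamma
\]
for some scalar $e^*_\gamma(y)$. The functionals $e^*_\gamma$ so defined
are biorthogonal to the $e_\gamma$ and have norm at most $2$. Note that
\begin{equation}\label{max}
\|y\|=\max_{\alpha\leq\kappa}\|y_\alpha\|=\max_M y .
\end{equation}
Define $Q:Y\longrightarrow X$ by $Qy=y_\kappa$. Then $\|Q\|\leq 1$,
$\|e_\gamma\|=1$ and $Qe_\gamma=x_\gamma$.

Finally, define a metric on $M$ by
\[
\hat\rho\big((\alpha,t,\sigma),(\alpha',t',\sigma')\big)=
\begin{cases}
\rho(t,t') & \text{if }(\alpha,\sigma)=(\alpha',\sigma'),\\
\rho(t,t')+2 & \text{otherwise.}
\end{cases}
\]

\begin{prop}\label{basis}
The covering space has the following properties.
\begin{enumerate}
\item $(e_\gamma,e^*_\gamma)_{\gamma<\kappa}$ is a strong Markushevich
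basis of $Y$.
\item The metric $\hat\rho$ fragments $M$.
\item If every element of $B_X$ is $1$-Lipschitz with respect to $\rho$,
then every element of $B_Y$ is $1$-Lipschitz with respect to $\hat\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
Given $y\in Y$ and $\beta\leq\kappa$, define $y^\beta\in C(M)$ by
\[
y^\beta(\alpha,t,\sigma)=y(\min\{\alpha,\beta\},t,\sigma).
\]
Then $y^0=0$, $y^\kappa=y$ and $y^{\beta+1}=y^\beta+e^*_\beta(y)e_\beta$.
If $\lambda\leq\kappa$ is a limit ordinal then
\[
\|y^\lambda-y^\beta\|=\sup_{\beta\leq\alpha\leq\lambda}\|y_\alpha-y_\beta\|
\to 0 \qquad\text{as }\beta\uparrow\lambda.
\]
By transfinite induction, every $y^\beta$ is in the closed linear span of
the $e_\gamma$, $\gamma\in\supp y$. This proves (1).

Let $A\subseteq M$ be non-empty. Take the least $\alpha$ which is the first
coordinate of a point of $A$, and choose $\sigma$ so that
$A'=A\cap(\{\alpha\}\times K\times\{\sigma\})$ is non-empty. As
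$[0,\alpha]$ is open, $A'$ is relatively open in $A$. Since $\rho$
fragments $K$, the set $A'$ has non-empty relatively open subsets of
arbitrarily small $\hat\rho$-diameter, which gives (2). Part (3) is
immediate from \eqref{max} and the definition of $\hat\rho$.
\end{proof}

Given a non-empty closed set $P\subseteq M$, let
\[
N_P(y)=\max_P y,\qquad y\in Y.
\]
This is a $1$-Lipschitz {\em sublinear} function, that is, it is
subadditive and positively homogeneous. We set $N_\varnothing=-\infty$. The
next lemma says that finitely many coefficients of $y$ are enough to locate
its maximum, up to countably many small sets.

\begin{lem}\label{pieces}
Let $P\subseteq M$ be non-empty and closed, and let $\eps>0$. There are
non-empty closed sets $P_{F,n}\subseteq P$ of $\hat\rho$-diameter less than
$\eps$, indexed by the finite sets $F\subseteq\kappa$ and by $n\in\nat$,
with the following property. For every $y\in Y$, there are a finite set
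$F\subseteq\supp y$ and $n\in\nat$ such that $N_{P_{F,n}}(y)=N_P(y)$.
\end{lem}

\begin{proof}
We define a decreasing transfinite sequence of closed sets, starting with
$C_0=P$ and taking intersections at limit stages. If $C_\xi$ is non-empty
then, by fragmentability and regularity, it has a non-empty relatively open
subset $U_\xi$ whose closure $R_\xi$ has $\hat\rho$-diameter less than
$\eps$. Put $C_{\xi+1}=C_\xi\setminus U_\xi$. By compactness, there is a
last ordinal $\zeta$ for which $C_\zeta$ is non-empty.

For $z\in Y$, let
\[
\Xi(z)=\setcomp{\xi\leq\zeta}{N_{C_{\xi+1}}(z)<N_{C_\xi}(z)}.
\]
This set contains $\zeta$. It is countable, because the open intervals
$(N_{C_{\xi+1}}(z),N_{C_\xi}(z))$, $\xi\in\Xi(z)$, are non-empty and
pairwise disjoint. Given a finite set $F$, let $(P_{F,n})_{n=1}^\infty$
list all the sets $R_\xi$ such that $\xi\in\Xi(z)$ for some rational linear
combination $z$ of the $e_\gamma$, $\gamma\in F$.

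Now take $y\in Y$. The set of points of $P$ where $y$ equals $N_P(y)$ is
compact, so there is a last $\xi$ for which it meets $C_\xi$. It then meets
$U_\xi$, and we have
\[
N_{C_{\xi+1}}(y)<N_{C_\xi}(y)=N_{R_\xi}(y)=N_P(y).
\]
The strict inequality persists in a neighbourhood of $y$. By Proposition
\ref{basis}(1), this neighbourhood contains a rational linear combination
$z$ of the $e_\gamma$, $\gamma\in F$, for some finite $F\subseteq\supp y$.
Hence $\xi\in\Xi(z)$, and $R_\xi=P_{F,n}$ for some $n$.
\end{proof}

\section{Smooth maxima}

In this section we show how to recover $N_P$ from the $N_{P_{F,n}}$, up to
a small error, without creating new points of non-differentiability. We
call a function on $Y$ {\em elementary} if, near each non-zero point, it is
a $C^\infty$-smooth function of finitely many continuous linear
functionals.

Fix a convex $C^\infty$-smooth function $\phi:\real\longrightarrow
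[0,\infty)$ which vanishes on $(-\infty,-1]$ and satisfies $\phi(0)=1$.
Then $\phi$ is non-decreasing, $\phi'>0$ wherever $\phi>0$, and
$\phi(t)\geq 1+t$ for $t\geq 0$. Define
\[
(Ty)(\gamma)=\frac{e^*_\gamma(y)}{2n_\gamma},\qquad\gamma<\kappa.
\]
We have $\|Ty\|_\infty\leq\|y\|$. By Proposition \ref{basis}(1), $T$ maps
$Y$ injectively into $c_0(\kappa)$. Composing $T$ with Kuiper's norm, we
obtain a continuous norm
\[
\nu(y)=\inf\bigg\{\lambda>0\;:\;\sum_{\gamma<\kappa}
\phi\bigg(\frac{2|(Ty)(\gamma)|}{\lambda}-2\bigg)\leq 1\bigg\}
\]
on $Y$, which satisfies
\begin{equation}\label{nu}
\|Ty\|_\infty\leq\nu(y)\leq 2\|Ty\|_\infty .
\end{equation}
The sum above is locally finite and $C^\infty$-smooth in $(y,\lambda)$. If
$y\neq0$ and $\lambda=\nu(y)$ then it equals $1$, and its derivative with
respect to $\lambda$ is negative. Therefore $\nu$ is elementary, by the
implicit function theorem. We shall measure all errors by $\nu$ rather than
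by the norm of $Y$. This is what will make the quotient isometric.

Let $I$ be a non-empty set and let $\eta_i\in(0,1]$, $i\in I$. For
$u\in\ell_\infty(I)$ and $\mu>0$, define
\[
\Phi_I(u,\mu)=\inf\bigg\{\lambda\in\real\;:\;\sum_{i\in I}
\phi\bigg(\frac{u_i-\lambda}{\eta_i\mu}\bigg)\leq 1\bigg\}.
\]

\begin{lem}\label{smoothmax}
The function $\Phi_I$ has the following properties.
\begin{enumerate}
\item $\sup_i u_i\leq\Phi_I(u,\mu)\leq\sup_i(u_i+\eta_i\mu)$.
\item $\Phi_I$ is subadditive, positively homogeneous, and non-decreasing
in both $u$ and $\mu$. Moreover,
$|\Phi_I(u,\mu)-\Phi_I(v,\mu)|\leq\|u-v\|_\infty$.
\item If $j\in J\subseteq I$ and $u_i+\eta_i\mu\leq u_j$ for all
$i\in I\setminus J$, then
$\Phi_I(u,\mu)=\Phi_J((u_i)_{i\in J},\mu)$.
\item If $I$ is finite then $\Phi_I$ is $C^\infty$-smooth on
$\real^I\times(0,\infty)$, and its partial derivatives with respect to the
$u_i$ are non-negative and have sum $1$.
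\end{enumerate}
\end{lem}

\begin{proof}
Call $\lambda$ admissible for $(u,\mu)$ if the sum is at most $1$. An
admissible $\lambda$ satisfies $\lambda\geq u_i$ for all $i$, and the $i$th
term vanishes when $\lambda\geq u_i+\eta_i\mu$. These two remarks prove (1)
and (3).

Suppose that $\lambda$ and $\lambda'$ are admissible for $(u,\mu)$ and
$(u',\mu')$, respectively. Since
\[
\frac{u_i+u_i'-\lambda-\lambda'}{\eta_i(\mu+\mu')}
=\frac{\mu}{\mu+\mu'}\cdot\frac{u_i-\lambda}{\eta_i\mu}
+\frac{\mu'}{\mu+\mu'}\cdot\frac{u'_i-\lambda'}{\eta_i\mu'}
\]
and $\phi$ is convex, $\lambda+\lambda'$ is admissible for
$(u+u',\mu+\mu')$. Positive homogeneity and monotonicity in $u$ are clear.
As $u_i-\lambda\leq0$, an admissible $\lambda$ remains admissible when
$\mu$ is decreased, so we also have monotonicity in $\mu$. Adding a
constant $c$ to every $u_i$ adds $c$ to $\Phi_I$. Together with
monotonicity, this gives the estimate in (2).

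If $I$ is finite then $\Phi_I(u,\mu)$ is the unique $\lambda$ at which the
sum equals $1$, and there its derivative with respect to $\lambda$ is
negative. Smoothness follows from the implicit function theorem. The rest
of (4) follows from monotonicity and the remark about adding constants.
\end{proof}

Next we define the rewards. For
$d=(\gamma,n,\sigma)\in\kappa\times\nat\times\{1,-1\}$, define
$m_d\in B_{Y^*}$ by
\[
m_d(y)=\sigma 2^{-n}(Ty)(\gamma).
\]
If $y\neq0$ then $m_d(y)>0$ for infinitely many $d$, while for each
$\theta>0$ we have $m_d(y)>\theta$ for only finitely many $d$. Thus we can
list the positive values, with multiplicity, as a sequence
$a_1(y)\geq a_2(y)\geq\dots$ tending to $0$. Set
\[
A(y)=\sum_{j=1}^\infty 2^{-j}a_j(y).
\]
The number $a_j(y)$ is the largest value of $\min_{d\in B}m_d(y)$, as $B$
ranges over sets of $j$ indices. Hence the $a_j$ and $A$ are $1$-Lipschitz
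on $Y\setminus\{0\}$.

Let $\Sigma$ be the set of non-empty finite sequences $s=(d_1,\dots,d_k)$
of distinct indices. We write $\ell(s)=k$, and let $\Gamma(s)\subseteq
\kappa$ be the set of first coordinates of the $d_j$. Define
\[
b_s=\sum_{j=1}^{k-1}2^{-j}m_{d_j}+2^{1-k}m_{d_k}.
\]
The coefficients have sum $1$, so $|b_s|\leq\nu$. Doubling the last
coefficient has the following effect: $b_s(y)$ exceeds $A(y)$ for some
arbitrarily long $s$, but it can do so only if $\Gamma(s)\subseteq\supp y$.

\begin{lem}\label{reward}
Let $y\in Y$ be non-zero.
\begin{enumerate}
\item Given $\theta>0$, there is a finite set $\Sigma_0\subseteq\Sigma$
such that $b_s(z)\leq A(z)+\theta$ whenever $s\notin\Sigma_0$, $z\neq0$ and
$\|z-y\|<\frac12\theta$.
\item Given a finite set $F\subseteq\supp y$, there are arbitrarily long
$s\in\Sigma$ such that $F\subseteq\Gamma(s)$ and
$b_s(y)\geq A(y)+6^{-\ell(s)}$.
\end{enumerate}
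\end{lem}

\begin{proof}
Let $s=(d_1,\dots,d_k)$ and $z\neq0$. The coefficients in $b_s$ are
non-increasing, and the $j$th largest of the numbers
$m_{d_1}(z),\dots,m_{d_k}(z)$ is at most $a_j(z)$. By the rearrangement
inequality,
\[
b_s(z)\leq\sum_{j=1}^{k-1}2^{-j}a_j(z)+2^{1-k}\min_j m_{d_j}(z)
\leq A(z)+2^{1-k}\min_j m_{d_j}(z).
\]
Suppose that $b_s(z)>A(z)+\theta$ and $\|z-y\|<\frac12\theta$. Then for
every $j$ we have $m_{d_j}(z)>\theta$, and so $m_{d_j}(y)>\frac12\theta$.
Only finitely many indices satisfy the last inequality, and only finitely
many elements of $\Sigma$ can be formed from them. This proves (1).

For (2), write $a_j=a_j(y)$, and enumerate the indices $d$ satisfying
$m_d(y)>0$ in such a way that $m_{d_j}(y)=a_j$. Let
$s_k=(d_1,\dots,d_k)$. The sets $\Gamma(s_k)$ increase to $\supp y$, so
they eventually contain $F$. Moreover,
\[
b_{s_k}(y)-A(y)=2^{-k}a_k-\sum_{j>k}2^{-j}a_j\geq 2^{-k}(a_k-a_{k+1}).
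\]
It remains to see that $a_k-a_{k+1}\geq3^{-k}$ for infinitely many $k$. If
not, then $a_k\leq\frac32 3^{-k}$ for all large $k$, because $a_j\to0$.
However, by looking at a single $\gamma$ where $|Ty|$ attains its maximum,
we see that $a_k\geq2^{-k}\|Ty\|_\infty$ for all $k$. As $Ty\neq0$, this is
a contradiction.
\end{proof}

From now on, we fix
\[
I=\setcomp{(s,F,n)}{s\in\Sigma,\ F\subseteq\Gamma(s),\ 1\leq n\leq\ell(s)}.
\]
For $i=(s,F,n)\in I$, we put $b_i=b_s$ and $\eta_i=7^{-\ell(s)}$. Given a
non-empty closed set $P\subseteq M$ and $\eps>0$, we fix sets $P_{F,n}$ as
in Lemma \ref{pieces} and write $P_i=P_{F,n}$, suppressing the dependence
on $\eps$.

We also need a measure of non-differentiability. If $f$ is a continuous
convex function on $Y$ and $H\subseteq Y$ is non-empty and bounded, let
\[
r_H(f,y)=\limsup_{t\downarrow0}\ \sup_{h\in H}
\frac{f(y+th)+f(y-th)-2f(y)}{t}.
\]
It is standard that $f$ is G\^ateaux differentiable at $y$ if and only if
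$r_H(f,y)=0$ for all singletons $H$, and Fr\'echet differentiable at $y$ if
and only if $r_{B_Y}(f,y)=0$.

\begin{prop}\label{glue}
Let $P\subseteq M$ be non-empty and closed, and let $\eps>0$. Suppose that
$q_i$, $i\in I$, are sublinear functions on $Y$ satisfying
\[
N_{P_i}\leq q_i\leq N_{P_i}+\eps\eta_i\nu .
\]
Put $u_i=q_i+\eps\big(b_i+(1-2\eta_i)\nu\big)$, and define
$q=G_\eps((q_i)_{i\in I})$ by $q(0)=0$ and
\[
q(y)=\Phi_I\big((u_i(y))_{i\in I},\,\eps\nu(y)\big),\qquad y\neq0 .
\]
Then the following statements hold.
\begin{enumerate}
\item $q$ is sublinear and $N_P\leq q\leq N_P+2\eps\nu$.
\item If every $q_i$ is linear then $q$ is elementary.
\item Given $y\neq0$ and a non-empty bounded set $H\subseteq Y$, there is
$i\in I$ such that $r_H(q,y)\leq r_H(q_i,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
The $q_i$ and $u_i$ are sublinear and bounded above by a fixed multiple of
the norm, so they are uniformly Lipschitz. In particular, $q$ is well
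defined. For all $i\in I$ we have
\begin{equation}\label{upper}
u_i+\eps\eta_i\nu\leq N_P+\eps(b_i+\nu).
\end{equation}
Hence $q\leq N_P+2\eps\nu$, by Lemma \ref{smoothmax}(1).

Let $y\neq0$. By Lemma \ref{pieces}, $N_{P_{F,n}}(y)=N_P(y)$ for some
finite $F\subseteq\supp y$ and some $n$. By Lemma \ref{reward}(2), we can
choose $s\in\Sigma$, of length $k\geq n$, such that
\[
F\subseteq\Gamma(s),\qquad b_s(y)\geq A(y)+6^{-k}
\qquad\text{and}\qquad 6^{-k}>2\cdot7^{-k}\nu(y).
\]
Then $j=(s,F,n)\in I$ and
\[
u_j(y)>N_P(y)+\eps\big(A(y)+\nu(y)\big).
\]
It follows that $q(y)\geq u_j(y)\geq N_P(y)$.

Positive homogeneity of $q$ follows from Lemma \ref{smoothmax}(2). By the
same lemma, if $z$, $z'$ and $z+z'$ are non-zero then
\[
q(z+z')\leq\Phi_I\big((u_i(z)+u_i(z'))_{i\in I},\,
\eps\nu(z)+\eps\nu(z')\big)\leq q(z)+q(z').
\]
The only other case to check is $z'=-z$, and here
$q(z)+q(-z)\geq N_P(z)+N_P(-z)\geq0$. This proves (1).

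Now we show that only finitely many of the $u_i$ matter near $y$. By
continuity, there are $\theta>0$ and a neighbourhood $V$ of $y$, not
containing $0$, such that
\[
u_j(z)>N_P(z)+\eps\big(A(z)+\theta+\nu(z)\big)
\qquad\text{and}\qquad\|z-y\|<\tfrac12\theta
\]
for all $z\in V$. Take $\Sigma_0$ from Lemma \ref{reward}(1), and let $J$
consist of $j$ and all elements of $I$ whose first entry is in $\Sigma_0$.
This set is finite. If $i\in I\setminus J$ and $z\in V$ then, by
\eqref{upper},
\[
u_i(z)+\eps\eta_i\nu(z)\leq N_P(z)+\eps\big(A(z)+\theta+\nu(z)\big)<u_j(z).
\]
Lemma \ref{smoothmax}(3) now yields
\begin{equation}\label{local}
q(z)=\Phi_J\big((u_i(z))_{i\in J},\,\eps\nu(z)\big),\qquad z\in V.
\end{equation}
Since $\Phi_J$ is $C^\infty$-smooth and $\nu$ is elementary, we obtain (2).

Finally, apply Taylor's formula to $\Phi_J$ in \eqref{local}. By Lemma
\ref{smoothmax}(4), there are numbers $c_i\geq0$, $i\in J$, having sum $1$,
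and $c\in\real$, such that
\begin{align*}
q(y+v)-q(y)&=\sum_{i\in J}c_i\big(u_i(y+v)-u_i(y)\big)\\
&\qquad+c\big(\nu(y+v)-\nu(y)\big)+O(\|v\|^2).
\end{align*}
Add this to the same formula for $-v$. The $b_i$ are linear and $\nu$ is
Fr\'echet differentiable at $y$, so they contribute only $o(\|v\|)$.
Therefore
\[
r_H(q,y)\leq\sum_{i\in J}c_i\,r_H(q_i,y)\leq\max_{i\in J}r_H(q_i,y),
\]
which proves (3).
\end{proof}

\section{The covering space has a smooth norm}

We now use the functions produced by Proposition \ref{glue} as its own
input. This pushes any failure of differentiability into smaller and
smaller subsets of $M$, where it must disappear.

\begin{prop}\label{sublinear}
There is a sublinear function $q$ on $Y$ which is G\^ateaux differentiable
at every non-zero point and satisfies
\[
\|y\|\leq q(y)\leq\|y\|+2\nu(y),\qquad y\in Y.
\]
If every element of $B_X$ is $1$-Lipschitz with respect to $\rho$, then $q$
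is Fr\'echet differentiable at every non-zero point. If $K$ is scattered
and $\rho$ is the discrete metric, then $q$ can be chosen to be elementary.
\end{prop}

\begin{proof}
We begin with the last statement. Take $P=M$ and $\eps=1$. The sets $P_i$
have $\hat\rho$-diameter less than $1$, so they are singletons and the
$N_{P_i}$ are linear. By \eqref{max} and Proposition \ref{glue}, the
function $q=G_1((N_{P_i})_{i\in I})$ is as required.

In the general case, we define functions $q^m_{P,\eps}$, simultaneously for
all non-empty closed $P\subseteq M$ and all $\eps\in(0,1]$, by
\[
q^0_{P,\eps}=N_P\qquad\text{and}\qquad
q^{m+1}_{P,\eps}=G_\eps\big((q^m_{P_i,\,\eps\eta_i/2})_{i\in I}\big).
\]
By induction and Proposition \ref{glue}(1), these functions are well
defined and sublinear, and
\begin{equation}\label{bounds}
N_P\leq q^m_{P,\eps}\leq N_P+2\eps\nu .
\end{equation}
We also have
\[
|q^{m+1}_{P,\eps}-q^m_{P,\eps}|\leq2^{1-m}\eps\nu .
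\]
For $m=0$ this follows from \eqref{bounds}. The inductive step follows from
the estimate in Lemma \ref{smoothmax}(2), as $\eps\eta_i/2\leq\eps/2$. Thus
at each point of $Y$ the functions $q^m_{P,\eps}$ converge, uniformly in
$(P,\eps)$. The limits $q_{P,\eps}$ are sublinear and satisfy
\eqref{bounds}. Using Lemma \ref{smoothmax}(2) once more, we get
\begin{equation}\label{fixed}
q_{P,\eps}=G_\eps\big((q_{P_i,\,\eps\eta_i/2})_{i\in I}\big).
\end{equation}

Set $q=q_{M,1}$. Fix $y\neq0$ and a non-empty bounded set $H\subseteq Y$.
Start from $(P^0,\eps_0)=(M,1)$, and apply \eqref{fixed} and Proposition
\ref{glue}(3) repeatedly. We obtain non-empty closed sets
$P^0\supseteq P^1\supseteq\dots$ and numbers $0<\eps_m\leq2^{-m}$, such
that $P^{m+1}$ has $\hat\rho$-diameter less than $\eps_m$, and
\[
r_H(q,y)\leq r_H(q_{P^m,\eps_m},y)\qquad\text{for all }m.
\]
Every sublinear function $f$ satisfies $f(y\pm th)\leq f(y)+tf(\pm h)$ for
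$t>0$, and so $r_H(f,y)\leq\sup_{h\in H}(f(h)+f(-h))$. Write
$\osc(h,P)=\max_P h-\min_P h$. By \eqref{bounds},
\begin{equation}\label{osc}
r_H(q,y)\leq\sup_{h\in H}\big(\osc(h,P^m)+4\eps_m\nu(h)\big)
\qquad\text{for all }m.
\end{equation}

The compact sets $P^m$ decrease to a non-empty set of $\hat\rho$-diameter
$0$, that is, to a point. Hence $\osc(h,P^m)\to0$ for every $h\in C(M)$. If
$H$ is a singleton, it follows from \eqref{osc} that $r_H(q,y)=0$. Thus $q$
is G\^ateaux differentiable at $y$. Under the Lipschitz hypothesis,
Proposition \ref{basis}(3) gives $\osc(h,P^{m+1})\leq\eps_m$ for all
$h\in B_Y$. Taking $H=B_Y$, we conclude that $q$ is Fr\'echet
differentiable at $y$.
\end{proof}

\begin{thm}\label{general}
Let $K$ be a compact space fragmented by a metric $\rho$, and let $X$ be a
closed subspace of $C(K)$. Then $X$ is isometric to a quotient of a Banach
space of the same density character, whose norm can be chosen to be
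\begin{enumerate}
\item G\^ateaux smooth and strictly convex;
\item Fr\'echet smooth and strictly convex, if every element of $B_X$ is
$1$-Lipschitz with respect to $\rho$;
\item elementary, if $K$ is scattered.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $X$ is non-zero and, in (3), that $\rho$ is the discrete
metric. Let $Y$ be the covering space, which has density character
$\kappa$, and take $q$ from Proposition \ref{sublinear}. In case (3), set
\[
\tri y\tri=\tfrac12\big(q(y)+q(-y)\big).
\]
In cases (1) and (2), add to this the term $\|Ty\|_0$, where
$\|\cdot\|_0\leq\|\cdot\|_\infty$ is an equivalent norm on $c_0(\kappa)$
which is both strictly convex and Fr\'echet smooth. Such a norm exists by
Asplund averaging; see \cite[Sections II.4 and II.7]{dgz:93}. As $T$ is
injective, the extra term is Fr\'echet smooth away from $0$ and makes the
sum strictly convex.

In each case, $\tri\cdot\tri$ is a norm with the stated properties, and by
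\eqref{nu},
\[
\|y\|\leq\tri y\tri\leq\|y\|+3\nu(y)\leq7\|y\|.
\]
Let $B$ be its closed unit ball. The first inequality shows that
$Q(B)\subseteq B_X$. By \eqref{nu}, we have $\nu(e_\gamma)\leq1/n_\gamma$,
whence
\[
\tri e_\gamma\tri\leq1+3/n_\gamma\qquad\text{and}\qquad
Qe_\gamma=x_\gamma .
\]
Each element of $E$ occurs as $x_\gamma$ with $n_\gamma$ arbitrarily large.
Therefore the closure of $Q(B)$ contains $E$, and so equals $B_X$. By the
usual iteration from the proof of the open mapping theorem, $Q$ maps the
open unit ball of $(Y,\tri\cdot\tri)$ onto that of $X$. Thus $X$ is
isometric to $(Y,\tri\cdot\tri)/\ker Q$.
\end{proof}

The results stated in the introduction follow quickly.

\begin{proof}[Proof of Theorem \ref{main}]
Regard $X$ as a subspace of $C(K)$, where $K=(B_{X^*},w^*)$. If $K$ is
fragmentable, apply Theorem \ref{general}(1). If $X$ is Asplund then, by
Theorem \ref{known}(1), we can take $\rho$ to be the metric of the dual
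norm, and Theorem \ref{general}(2) applies.

Conversely, if $X$ is a quotient of a Banach space $Y$, then the adjoint of
the quotient map embeds $B_{X^*}$ in $B_{Y^*}$, both isometrically and
$w^*$-homeomorphically. Fragmentability by a given metric passes to
subspaces, so the remaining implications follow from Theorem \ref{known}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
If $K$ is fragmentable, apply Theorem \ref{general}(1) to $X=C(K)$, and
recall that $K$ embeds in $(X^*,w^*)$ by point evaluations. If $K$ is
Radon--Nikod\'ym, apply Theorem \ref{main}(1) to an Asplund space $X$ whose
dual contains a copy of $K$. In both cases, the adjoint of the quotient map
gives the required embedding. The converses follow from Theorem
\ref{known}, because $w^*$-compact sets are bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cinfty}]
The 1-point compactification $K$ of $L$ is scattered, and $C_0(L)$ is a
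closed subspace of $C(K)$. Apply Theorem \ref{general}(3).
\end{proof}

We finish with two remarks on the scope of Theorem \ref{main}. First, the
dual of the covering space cannot in general be made strictly convex. If it
were, its subspace $X^*$ would be strictly convex too, and this is
impossible for $X=C[0,\omega_1]$ under any equivalent norm
\cite{talagrand:86}. Second, for a general Asplund space the infinite
recursion in Proposition \ref{sublinear} controls only the first
derivative. We do not know whether every Asplund space is a quotient of a
Banach space having a $C^2$-smooth norm.

\bibliographystyle{amsplain}
\begin{thebibliography}{99}

\bibitem{asplund:68} E.\ Asplund, {\em Fr\'echet differentiability of
convex functions}, Acta Math. \textbf{121} (1968), 31--47.

\bibitem{bf:66} R.\ Bonic and J.\ Frampton, {\em Smooth functions on Banach
manifolds}, J.\ Math.\ Mech. \textbf{15} (1966), 877--898.

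\bibitem{day:55} M.\ M.\ Day, {\em Strict convexity and smoothness of
normed spaces}, Trans.\ Amer.\ Math.\ Soc. \textbf{78} (1955), 516--528.

\bibitem{dgz:93} R.\ Deville, G.\ Godefroy and V.\ Zizler, {\em Smoothness
and renormings in Banach spaces}, Longman, Harlow, 1993.

\bibitem{el:76} I.\ Ekeland and G.\ Lebourg, {\em Generic
Fr\'echet-differentiability and perturbed optimization problems in Banach
spaces}, Trans.\ Amer.\ Math.\ Soc. \textbf{224} (1976), 193--216.

\bibitem{gasparis:09} I.\ Gasparis, {\em New examples of $c_0$-saturated
Banach spaces II}, J.\ Funct.\ Anal. \textbf{256} (2009), 3830--3840.

\bibitem{haydon:90} R.\ Haydon, {\em A counterexample to several questions
about scattered compact spaces}, Bull.\ London Math.\ Soc. \textbf{22}
(1990), 261--268.

\bibitem{haydon:96} R.\ Haydon, {\em Smooth functions and partitions of
unity on certain Banach spaces}, Q.\ J.\ Math. \textbf{47} (1996),
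455--468.

\bibitem{haydon:99} R.\ Haydon, {\em Trees in renorming theory}, Proc.\
London Math.\ Soc. \textbf{78} (1999), 541--584.

\bibitem{jr:85} J.\ E.\ Jayne and C.\ A.\ Rogers, {\em Borel selectors for
upper semi-continuous set-valued maps}, Acta Math. \textbf{155} (1985),
41--79.

\bibitem{np:75} I.\ Namioka and R.\ R.\ Phelps, {\em Banach spaces which
are Asplund spaces}, Duke Math.\ J. \textbf{42} (1975), 735--750.

\bibitem{ost:12} J.\ Orihuela, R.\ J.\ Smith and S.\ Troyanski, {\em
Strictly convex norms and topology}, Proc.\ London Math.\ Soc.
\textbf{104} (2012), 197--222.

\bibitem{ppn:90} D.\ Preiss, R.\ R.\ Phelps and I.\ Namioka, {\em Smooth
Banach spaces, weak Asplund spaces and monotone or usco mappings}, Israel
J.\ Math. \textbf{72} (1990), 257--279.

\bibitem{ribarska:92} N.\ K.\ Ribarska, {\em The dual of a G\^ateaux smooth
Banach space is weak star fragmentable}, Proc.\ Amer.\ Math.\ Soc.
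\textbf{114} (1992), 1003--1008.

\bibitem{schechtman:75} G.\ Schechtman, {\em On Pe{\l}czy\'nski's paper
``Universal bases''}, Israel J.\ Math. \textbf{22} (1975), 181--184.

\bibitem{smith:09} R.\ J.\ Smith, {\em Gruenhage compacta and strictly
convex dual norms}, J.\ Math.\ Anal.\ Appl. \textbf{350} (2009), 745--757.

\bibitem{smith:11} R.\ J.\ Smith, {\em Tree duplicates,
$G_\delta$-diagonals and Gruenhage spaces}, arXiv preprint, February 2011.

\bibitem{smith:19} R.\ J.\ Smith, {\em A topological characterization of
dual strict convexity in Asplund spaces}, arXiv:1909.00678.

\bibitem{smith:24} R.\ J.\ Smith, {\em Gruenhage spaces and their influence
on Banach space renorming theory}, arXiv:2412.04401.

\bibitem{talagrand:86} M.\ Talagrand, {\em Renormages de quelques $C(K)$},
Israel J.\ Math. \textbf{54} (1986), 327--334.

\bibitem{troyanski:71} S.\ Troyanski, {\em On locally uniformly convex and
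differentiable norms in certain non-separable Banach spaces}, Studia Math.
\textbf{37} (1971), 173--180.

\end{thebibliography}

\end{document}
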